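\documentclass{article}
\usepackage[a4paper,total={140mm,237mm},left=35mm,top=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathpazo,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\EEmb}{EEmb}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\pw}{\tau_{\mathrm{pw}}}
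\newcommand{\eq}{\mathrm{eq}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\hyp}{$(\spadesuit)$}
\newcommand{\ind}{\mathrel{\ooalign{\hidewidth$\vert$\hidewidth\cr\raisebox{-.9ex}{$\smile$}}}}

\title{Small index subgroups and Polish topologies\\ on automorphism groups of $\NSOP_n$ structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture going back to Lascar predicts that a countable saturated structure $\M$ can fail the small index property only because of its Galois groups. We prove that every subgroup of $\Aut(\M)$ of index less than $2^{\aleph_0}$ contains all Lascar strong automorphisms over some finite set, in two settings. The first consists of the $\NSOP_1$ theories with existence and finite multiplicity. The second consists of the $\omega$-categorical $\NSOP_n$ theories, for arbitrary $n$, with existence and uniformly bounded Lascar diameters; these last two conditions hold whenever $\Aut(\M)$ is amenable. For $G$-finite structures in either class we obtain the small index property and automatic continuity. For $\omega$-categorical structures with no algebraicity which satisfy our assumptions over imaginaries, we show without $G$-finiteness that $\Aut(\M)$ has a unique Polish group topology. This solves Rubin's reconstruction problem for these structures. The main model-theoretic ingredient is an amalgamation theorem for long non-dividing chains in $\NSOP_n$ theories.
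\end{abstract}

\textbf{MSC classes:} 03C15, 03C35, 03C45, 20B27, 22A05.

\tableofcontents

\section{Introduction}

\subsection{Recovering a topology from a group}

Let $\M$ be a countable saturated structure with domain $\Omega$, for instance an $\omega$-categorical one. The group $G=\Aut(\M)$ is Polish under the topology $\pw$ of pointwise convergence. In the $\omega$-categorical case the topological group determines $\M$ up to bi-interpretability~\cite{AZ}. De la Nuez Gonz\'alez, Ghadernezhad, Marimon and Pinsker~\cite{NGMP} organise their study of $\pw$ around two questions: how much of $\M$ can be recovered from the algebraic structure of its symmetries alone, and how $\pw$ compares with other compatible topologies. Their theorems concern topologies coarser than $\pw$. Here we consider separable topologies on $G$ which have no assumed relation to $\pw$.

The central notion is the \textbf{small index property}: every subgroup of index less than $2^{\aleph_0}$ is open. A closely related one is \textbf{automatic continuity}: every homomorphism to a separable topological group is continuous.

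\subsection{The small index property}

The small index property is known for the pure set~\cite{DNT}, the rational order and the atomless Boolean algebra~\cite{Truss}, the random graph and all $\omega$-stable $\omega$-categorical structures~\cite{HHLS}, and many free amalgamation classes~\cite{Herwig}. A recent preprint of Lupini adds the random poset (see~\cite{poset}). The main general method goes through ample generics~\cite{HHLS,KR}, which are usually obtained by extending partial automorphisms inside finite structures. This has to be verified class by class.

The property can fail. In an example of Cherlin and Hrushovski, $G$ maps onto an infinite elementary abelian profinite group, and so has non-open subgroups of index two. Refinements of this example give $\omega$-categorical structures which are not determined by their abstract automorphism groups~\cite{EH,BEKP}. The profinite quotients responsible are Galois groups in the sense of Lascar~\cite{Las82}, and $\M$ is called \textbf{$G$-finite} if its Galois groups over finite sets are finite. \textbf{Lascar's conjecture}, which goes back to~\cite{Las91}, is that every $G$-finite countable saturated structure has the small index property. For uncountable saturated structures the analogous property is a theorem of Lascar and Shelah~\cite{LS}.

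\subsection{Structures with no algebraicity}

Rubin~\cite{Rubin} gave conditions under which an isomorphism between the automorphism groups of two $\omega$-categorical structures with no algebraicity is induced by a bijection of their domains; see also~\cite{BM}. For monoids of elementary embeddings this holds with no further conditions. For groups the general problem is open~\cite{MP,NGMP}. It does not reduce to the small index property, since the Cherlin--Hrushovski structure has no algebraicity.

\section{Results}

All notions are defined in Section~\ref{sec:prelim}. For finite $A\subseteq\Omega$, let $G_A^\circ$ be the group of Lascar strong automorphisms of $\M$ over $A$. We work under the following assumption.

\begin{itemize}
\item[\hyp] $\M$ is countable and saturated, and its theory $T$ has finite multiplicity. Every finite set is an extension base for forking. Moreover, one of the following holds:
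\begin{enumerate}[label=(\Roman*)]
\item $T$ is $\NSOP_1$;
\item $T$ is $\omega$-categorical and $\NSOP_n$ for some $n\geq3$, and the diameters of Lascar strong types over finite sets have a common finite bound.
\end{enumerate}
\end{itemize}

Finite multiplicity is automatic if $\M$ is $\omega$-categorical or $G$-finite. Simple theories satisfy (I) and the assumption on extension bases. We show in Section~\ref{sec:examples} that every $\omega$-categorical $\NSOP_n$ structure with amenable automorphism group satisfies \hyp.

\begin{thmx}[Theorem~\ref{thm:main}]\label{A}
Assume \hyp. Then every subgroup of $G$ of index less than $2^{\aleph_0}$ contains $G_A^\circ$ for some finite $A\subseteq\Omega$. So does the preimage of any identity neighbourhood under any homomorphism from $G$ to a separable topological group.
\end{thmx}

If $\M$ is $\omega$-categorical and satisfies \hyp, then $G_A^\circ$ is the intersection of the open subgroups of finite index of the pointwise stabiliser $G_A$. Theorem~\ref{A} then says that $G$ has the small index property if and only if all the profinite groups $G_A/G_A^\circ$ have it. It also gives Lascar's conjecture under \hyp:

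\begin{thmx}\label{B}
Assume \hyp{} and that $\M$ is $G$-finite. Then $G$ has the small index property and automatic continuity, and $\pw$ is its only Polish group topology.
\end{thmx}

Uniqueness of the topology often survives when the small index property fails. We say that \hyp{} holds \textbf{over imaginaries} if its conditions on finite sets hold for finite sets of imaginaries. This is so for $\omega$-categorical structures which are simple, or which are $\NSOP_n$ with amenable automorphism group.

\begin{thmx}\label{C}
Let $\M$ be $\omega$-categorical and satisfy \hyp{} over imaginaries. Suppose that $G$ has no non-trivial closed normal subgroup of finite exponent. Then $\pw$ is the only Polish group topology on $G$.

The condition on normal subgroups holds if $\M$ has no algebraicity. In that case, for every $\omega$-categorical $\N$ with no algebraicity, every group isomorphism $\Aut(\M)\to\Aut(\N)$ is induced by a bijection between the domains.
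\end{thmx}

In~\cite{NGMP}, independent $3$-amalgamation is used to show that products of stabilisers along suitable chains are large. In case (I) we can argue in the same way, using the independence theorem. In case (II) there is no independence theorem, and we prove the following substitute. Here $\Gamma$ is the automorphism group of a monster model.

\begin{thmx}\label{D}
Let $T$ be $\omega$-categorical and $\NSOP_n$, where $n\geq 3$. Let $B$ be a finite set, possibly of imaginaries, over which Lascar strong types have diameter at most $\delta$. Put $k=(2\delta+2)(n-1)+1$. Let $X_1,\dots,X_k\supseteq B$ be countable sets such that $\tp(X_j/X_{j-1})$ does not divide over $B$ for $2\leq j\leq k$. Then $\Gamma_{X_1}\cdots\Gamma_{X_k}$ contains a coset of the group of Lascar strong automorphisms over $B$.
\end{thmx}

The proof of Theorem~\ref{A} has two further steps. In Section~\ref{sec:L} we describe, for an arbitrary theory, a group $L$ of automorphisms of a countable model which has automatic continuity for a Polish topology finer than $\pw$. In Section~\ref{sec:main} we factor a whole sequence of Lascar strong automorphisms into boundedly many sequences, each converging to $1$ in a fixed copy of $L$ inside $G$. The copies are built together with the factorisation. Theorem~\ref{D} is proved in Section~\ref{sec:chains} and Theorem~\ref{C} in Section~\ref{sec:unique}.

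We do not settle Lascar's conjecture in general. In particular, our results say nothing about theories with the strict order property.

\section{Preliminaries}\label{sec:prelim}

Languages are countable. We fix a monster model $\C\succeq\M$, put $\Gamma=\Aut(\C)$, and write $\Gamma_X$ for the pointwise stabiliser of $X$. Unless stated otherwise, models are small elementary submodels of $\C$. We identify sets with fixed enumerations. In this section and the next, $B$ is a finite set which may contain imaginaries, and a model $N$ contains $B$ if $B\subseteq N^{\eq}$. A structure has \textbf{no algebraicity} if the stabiliser of each finite set has only infinite orbits outside that set.

\subsection{Lascar strong types}

The group $\Gamma_X^\circ$ of \textbf{Lascar strong automorphisms} over $X$ is generated by the groups $\Gamma_N$, for models $N$ containing $X$. It is normal in $\Gamma_X$, and $\Gamma_X/\Gamma_X^\circ$ is the \textbf{Galois group} over $X$. The orbits of $\Gamma_X^\circ$ are the \textbf{Lascar strong types} over $X$. We write $d_B(a,b)\leq m$ if $b=h_1\cdots h_m(a)$, where each $h_i$ fixes pointwise a model containing $B$. Diameters refer to $d_B$. The following is standard.

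\begin{fact}\label{fact:lascar}
\begin{enumerate}[label=(\alph*)]
\item The relation $d_B(x,y)\leq m$ is type-definable over $B$. It holds of two tuples if it holds of all corresponding finite subtuples.
\item An element of $\Gamma_B$ lies in $\Gamma_B^\circ$ if and only if it preserves the Lascar strong type over $B$ of an enumeration of some model containing $B$.
\item If $T$ is $\omega$-categorical, Lascar strong types of finite tuples over $B$ coincide with strong types, and there are finitely many of each length. If their diameters have a common bound, then by (a) and (b), $\Gamma_B^\circ$ is the pointwise stabiliser of $\acl^{\eq}(B)$.
\end{enumerate}
\end{fact}

For finite $A\subseteq\Omega$, the group $G_A^\circ$ consists of those $g\in G$ for which some, equivalently every, extension to $\C$ lies in $\Gamma_A^\circ$. We say that $T$ has \textbf{finite multiplicity} if every type of a finite tuple over a finite set splits into finitely many Lascar strong types.

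\begin{lemma}\label{lem:realise}
Suppose that $T$ has finite multiplicity. For all finite $A\subseteq\Omega$ and $F\subseteq\C$ there is $h\in\Gamma_A^\circ$ with $h(F)\subseteq\Omega$.
\end{lemma}
\begin{proof}
Choose representatives of the Lascar strong types in $\tp(F/A)$. By saturation, an element of $\Gamma_A$ moves all of them into $\Omega$. Their images again represent all these Lascar strong types.
\end{proof}

\subsection{Forking and strong order properties}

We write $X\ind_BZ$ if $\tp(X/BZ)$ does not fork over $B$. The set $B$ is an \textbf{extension base} if $X\ind_BB$ for all $X$. If all finite sets are extension bases then all sets are, and $T$ is said to have \textbf{existence}. In any theory $\ind$ satisfies extension and base monotonicity. We use the latter in the following form: if $X\ind_BZ$ and $B\subseteq B'\subseteq Z$, then $XB'\ind_{B'}Z$.

\begin{lemma}\label{lem:ext}
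If $B\subseteq C$ and $X\ind_BC$, then for every small $Z$ there is $h\in\Gamma_C^\circ$ with $h(X)\ind_BCZ$.
\end{lemma}
\begin{proof}
By extension and invariance there is a model $N\supseteq C$ with $X\ind_BN$. By extension again there is $h\in\Gamma_N$ with $h(X)\ind_BNZ$.
\end{proof}

For $n\geq3$, a formula $\Phi(x,y)$ has $\mathrm{SOP}_n$ if some sequence $(a_m)_{m<\omega}$ satisfies $\Phi(a_l,a_m)$ for all $l<m$, while
\[\Phi(x_1,x_2)\wedge\dots\wedge\Phi(x_{n-1},x_n)\wedge\Phi(x_n,x_1)\]
is inconsistent. A theory is $\NSOP_n$ if no formula has $\mathrm{SOP}_n$~\cite{Shelah}. This is preserved by naming parameters, real or imaginary. About $\NSOP_1$ we need only the following.

\begin{fact}[Dobrowolski, Kim and Ramsey~\cite{DKR}]\label{fact:DKR}
Let $T$ be $\NSOP_1$ with existence. Then Kim-independence $\ind^K$ is symmetric and is implied by $\ind$. If $a$ and $a'$ have the same Lascar strong type over $B$, and $a\ind^K_Bb$, $a'\ind^K_Bc$ and $b\ind^K_Bc$, then some $a''$ satisfies $a''\equiv_{Bb}a$ and $a''\equiv_{Bc}a'$.
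\end{fact}

By compactness, the tuples here may be infinite.

\subsection{Large subsets of groups}

A subset $W$ of a group is \textbf{large} if $W=W^{-1}$ and, for every family $(g_\alpha)_{\alpha\in2^\omega}$ in the group, there are $\alpha\neq\beta$ with $g_\alpha^{-1}g_\beta\in W$. Subgroups of index less than $2^{\aleph_0}$ are large. So are symmetric identity neighbourhoods in separable topological groups. The preimage of a large set under a homomorphism is large. For the descriptive set theory used below, see~\cite{Kechris}.

\section{Chains and their amalgamation}\label{sec:chains}

\subsection{Independent chains}

\begin{definition}
An \textbf{independent chain} over $B$ is a sequence $X_1,\dots,X_k$ of countable sets containing $B$ such that $X_j\ind_BX_{j-1}$ for $2\leq j\leq k$. We say that $T$ has \textbf{$k$-chain amalgamation over $B$} if $B$ is an extension base and, for every such chain, $\Gamma_{X_1}\cdots\Gamma_{X_k}$ contains a coset of $\Gamma_B^\circ$.
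\end{definition}

A \textbf{copy} of the chain is a sequence $X'_1,\dots,X'_k$ with $X'_jX'_{j+1}\equiv X_jX_{j+1}$ for all $j<k$. The next observation appears for finite sets in~\cite{NGMP}.

\begin{observation}\label{obs:chain}
If some copy of the chain begins with $X_1$ and ends with $g(X_k)$, then $g\in\Gamma_{X_1}\cdots\Gamma_{X_k}$. Indeed, choose $t_j\in\Gamma$ sending $X_jX_{j+1}$ to $X'_jX'_{j+1}$, and write $g=t_1(t_1^{-1}t_2)\cdots(t_{k-1}^{-1}g)$.
\end{observation}

\begin{observation}\label{obs:models}
Suppose that $T$ has $k$-chain amalgamation over $B$. By Lemma~\ref{lem:ext}, every countable model containing $B$ begins an independent chain of its conjugates over $B$. For a chain of models, $\Gamma_{X_1}\cdots\Gamma_{X_k}$ is contained in $\Gamma_B^\circ$, and hence equals it. In particular, Lascar strong types over $B$ have diameter at most $k$.
\end{observation}

\begin{prop}\label{prop:nsop1}
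An $\NSOP_1$ theory with existence has $4$-chain amalgamation over every finite set.
\end{prop}
\begin{proof}
Let $X_1,\dots,X_4$ be an independent chain over $B$ and let $g\in\Gamma_B^\circ$. By Lemma~\ref{lem:ext} there is $h\in\Gamma_{X_1}^\circ$ with $hX_2\ind_BgX_4$. The tuples $hX_3$ and $gX_3$ have the same Lascar strong type over $B$. We have $hX_3\ind^K_BhX_2$ and, by symmetry, $gX_3\ind^K_BgX_4$. Fact~\ref{fact:DKR} gives $X'_3$ such that $X_1,hX_2,X'_3,gX_4$ is a copy of the chain. Apply Observation~\ref{obs:chain}.
\end{proof}

\subsection{Long chains in $\NSOP_n$ theories}

In this subsection $T$ is $\omega$-categorical, and we add $B$ to the language. Types of finite tuples are thus isolated, and all models are $\omega$-saturated. We first show that $n-1$ non-dividing steps lead from anywhere into any model.

\begin{lemma}\label{lem:ladder}
Suppose that $T$ is $\NSOP_n$. Let $c_1,\dots,c_n$ be finite tuples such that $\tp(c_j/c_{j-1})$ does not divide over $\emptyset$ for $2\leq j\leq n$. Let $p_j$ be a formula isolating $\tp(c_{j-1}c_j)$, and put
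\[R(x_1,x_n):=\exists x_2\dots x_{n-1}\ \bigwedge_{j=2}^np_j(x_{j-1},x_j).\]
Then for every $a\equiv c_1$ and every model $N$ there is a tuple $b$ in $N$ with $R(a,b)$.
\end{lemma}
\begin{proof}
Say that $a$ \emph{avoids} $N$ if there is no such $b$, and suppose that some $a\equiv c_1$ avoids some model $N$. Every finite tuple has a conjugate in $N$. So, by compactness, every model is avoided by some conjugate of $c_1$.

A \emph{ladder of height $j$} consists of models $N^0\preceq N^1\preceq\cdots$ and tuples $c_i^m\equiv c_i$ in $N^m$, for $1\leq i\leq j$ and $m<\omega$, such that for all $l<m$
\begin{equation}\label{eq:ladder}
c_1^m\text{ avoids }N^l,\qquad\text{and}\qquad p_i(c_{i-1}^l,c_i^m)\text{ holds for }2\leq i\leq j.
\end{equation}
By the first paragraph there is a ladder of height $1$.

Suppose that we have a ladder of height $j<n$. Regard it as a two-sorted structure with sorts $\bigcup_mN^m$ and $(\omega,<)$, the relation ``$y\in N^m$'', and the functions $m\mapsto c_i^m$. The conditions defining a ladder are first-order in this structure. Some elementary extension contains an increasing indiscernible $\omega$-sequence in the second sort. Restricting to these indices, we obtain a ladder in which $(c_j^m)_{m<\omega}$ is indiscernible. By non-dividing, $\{p_{j+1}(c_j^l,x):l<\omega\}$ is consistent. Hence we can choose $c_{j+1}^m$ in $N^m$ satisfying $p_{j+1}(c_j^l,x)$ for all $l\leq m$. This gives a ladder of height $j+1$.

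Now take a ladder of height $n$, and let
\[\Phi(x_1\dots x_n;\,y_1\dots y_n):=\neg R(y_1,x_n)\wedge\bigwedge_{j=2}^np_j(x_{j-1},y_j).\]
By~\eqref{eq:ladder}, $\Phi(\bar c^{\,l};\bar c^{\,m})$ holds for all $l<m$. Suppose that $\bar z^1,\dots,\bar z^n$ form a $\Phi$-cycle. Then $p_j(z_{j-1}^{j-1},z_j^j)$ holds for $2\leq j\leq n$, so $R(z_1^1,z_n^n)$ holds. This contradicts $\Phi(\bar z^n;\bar z^1)$. Thus $\Phi$ has $\mathrm{SOP}_n$, a contradiction.
\end{proof}

The next lemma uses almost periodic types in the sense of Newelski~\cite{Newelski}.

\begin{lemma}\label{lem:ap}
In a larger monster model $\C^*\succeq\C$ there is a model $N^*$ with the following property. For all finite tuples $z$ in $N^*$ and $y$ in $\C$, and every model $N\preceq\C$, there is $y'$ in $N$ with $zy'\equiv zy$.
\end{lemma}
\begin{proof}
Consider the compact space of types over $\C$ which extend the type of an enumeration of a fixed countable model. Let $I$ be a minimal non-empty closed $\Gamma$-invariant subset of it, and let $N^*$ realise a member of $I$.

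Let $\psi$ isolate $\tp(zy)$, and let $x$ be the variables corresponding to $z$. By minimality, the conjugates of the open set defined by $\psi(x,y)$ cover $I$. So finitely many of them do, say those defined by $\psi(x,y_1),\dots,\psi(x,y_r)$. Since $I$ is invariant and $N$ is $\omega$-saturated, we may take $y_1,\dots,y_r$ in $N$. Then $\psi(z,y_i)$ holds for some $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Suppose first that the $X_j$ are finite. Cut the $k-1$ links of the chain into $2\delta+2$ consecutive blocks of $n-1$ links. Let $R_1,\dots,R_{2\delta+2}$ be the formulas which Lemma~\ref{lem:ladder} associates with these blocks. Applying that lemma in $\C^*$, alternately to the models $N^*$ and $\C$, we find a sequence
\[X_1,\ z_0,\ y_1,\ z_1,\ \dots,\ y_\delta,\ z_\delta,\ b\]
whose consecutive pairs satisfy $R_1,\dots,R_{2\delta+2}$. Here the $z_i$ lie in $N^*$, while the $y_i$ and $b$ lie in $\C$.

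Let $b'$ in $\C$ have the same Lascar strong type as $b$. Write $b'=h_1\cdots h_\delta(b)$, where $h_i$ fixes a model $N_i\preceq\C$ pointwise. Extend each $h_i$ to $\C^*$, and put $t_i=h_1\cdots h_i$ and $t_0=1$. By Lemma~\ref{lem:ap} there is $y'_i$ in $N_i$ with $z_{i-1}z_iy'_i\equiv z_{i-1}z_iy_i$. Since $t_{i-1}y'_i=t_iy'_i$, the consecutive pairs of
\[X_1,\ z_0,\ t_0y'_1,\ t_1z_1,\ t_1y'_2,\ \dots,\ t_{\delta-1}y'_\delta,\ t_\delta z_\delta,\ b'\]
also satisfy $R_1,\dots,R_{2\delta+2}$. Hence some copy of the chain begins with $X_1$ and ends with $b'$.

In general, let $X_j^r$ be the initial segment of $X_j$ of length $r$. Call a Lascar strong type of $r$-tuples \emph{good} if each of its members ends a copy of $X_1^r,\dots,X_k^r$ which begins with $X_1^r$. We have shown that there are good types of every length. There are finitely many of each length, each is a definable set, and their restrictions to initial segments are good. By K\"onig's lemma and compactness there is $\pi\in\Gamma$ such that all initial segments of $\pi(X_k)$ have good types. Let $g$ be Lascar strong. By compactness, some copy of the whole chain begins with $X_1$ and ends with $g\pi(X_k)$. By Observation~\ref{obs:chain}, $g\pi\in\Gamma_{X_1}\cdots\Gamma_{X_k}$.
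\end{proof}

By Proposition~\ref{prop:nsop1} and Theorem~\ref{D}, assumption \hyp{} gives a single $k$ such that $T$ has $k$-chain amalgamation over all finite sets. If \hyp{} holds over imaginaries, the same is true over finite sets of imaginaries.

\section{An auxiliary Polish group}\label{sec:L}

This section needs no assumption on $T$. It adapts Lascar's treatment of models of arithmetic~\cite{Las94} and the use of existentially closed automorphisms in~\cite{LS}. The tree argument is that of~\cite{HHLS,KR}.

Fix a sufficiently large regular cardinal $\theta$ and a countable $\HH\preceq(H(\theta),\in)$ with $\M,\C\in\HH$. Let $\Y$ be the set of countable models $Y\preceq\C$ which are elements of $\HH$. Then $\Y$ is countable and directed under inclusion. Its union is the countable model $\M^*:=\C\cap\HH$. Put
\[L:=\{u\in\Aut(\M^*): u\res Y\in\HH\text{ and }u^{-1}\res Y\in\HH\text{ for all }Y\in\Y\}.\]
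Give $L$ the group topology in which the pointwise stabilisers $L_Y$, for $Y\in\Y$, form a basis at the identity. These subgroups have countable index. A sequence $(u_s)$ converges in $L$ if $u_s\res Y$ and $u_s^{-1}\res Y$ are eventually constant for each $Y\in\Y$. So $L$ is Polish. Every element of $\Gamma\cap\HH$ restricts to an element of $L$.

\subsection{Generic tuples}

Fix $m$. A \textbf{system} is a countable model of $T$ with an $m$-tuple of automorphisms. Embeddings of systems are elementary maps commuting with the automorphisms. A \textbf{base} is a system over which any two extensions can be amalgamated. After Morleyisation, systems are the countable models of a $\forall\exists$-theory. Existentially closed models are amalgamation bases~\cite[Chapter~8]{Hodges}, so every system extends to a base.

Call $Y\in\Y$ a \textbf{base for} $\bar u\in L^m$ if $\bar u$ restricts to a tuple of automorphisms of $Y$ and $(Y,\bar u\res Y)$ is a base. Call $\bar u$ \textbf{generic} if the following hold.
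\begin{enumerate}[label=(G\arabic*)]
\item Every member of $\Y$ is contained in a base for $\bar u$.
\item Let $Y$ be a base for $\bar u$, and let $e\in\HH$ embed $(Y,\bar u\res Y)$ into a system $Z\in\HH$. Then some $f\in\HH$ embeds $Z$ into $(\M^*,\bar u)$ with $fe=\mathrm{id}_Y$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
The generic tuples are comeagre in $L^m$. If two generic tuples agree on a common base $Y$, then they are conjugate by an element of $L_Y$.
\end{lemma}
\begin{proof}
A system $(Y_1,\bar\gamma)\in\HH$ with $Y_1\in\Y$ defines the open set $\{\bar u:\bar u\res Y_1=\bar\gamma\}$. By elementarity, every elementary map in $\HH$ between countable subsets of $\C$ extends to an element of $\Gamma\cap\HH$. So these open sets are non-empty. For the same reason, every non-empty open set contains one of them, with $Y_1$ as large as we wish.

Each of (G1) and (G2) consists of countably many requirements, each about one $Y\in\Y$. Fix a requirement and an open set as above with $Y\subseteq Y_1$. For (G1), extend $(Y_1,\bar\gamma)$ to a base. For (G2), the hypothesis of the requirement is decided by $\bar\gamma$; if it holds, amalgamate $(Y_1,\bar\gamma)$ with $Z$ over $Y$. The resulting system can be placed in $\C$ over $Y_1$, and by elementarity all this can be done in $\HH$. We obtain a smaller non-empty open set on which the requirement holds. This proves the first statement.

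For the second, let $\bar u,\bar v$ be the two tuples. Let $f\in\HH$ be an isomorphism of systems from a base for $\bar u$ onto a base for $\bar v$. By (G1) for $\bar u$ and (G2) for $\bar v$, we can extend $f$ to another such isomorphism whose domain contains any given member of $\Y$. The same holds for the range. Now go back and forth, starting from $\mathrm{id}_Y$.
\end{proof}

\subsection{Large subsets of $L$}

\begin{prop}\label{prop:L}
If $W\subseteq L$ is large, then $W^8$ is a neighbourhood of the identity.
\end{prop}
\begin{proof}
We may assume that $L$ is not discrete. If $W$ were meagre, Mycielski's theorem would give a Cantor set in which no two distinct points $x,y$ satisfy $x^{-1}y\in W$. So $W$ is non-meagre. Hence there is an open $U\ni1$ such that $W^2$ is non-meagre in every non-empty open subset of $U$.

By Pettis' theorem it suffices to show that $W^4$ is comeagre in some non-empty open set. Suppose not, so that $L\setminus W^4$ is non-meagre in every non-empty open set. By Lemma~\ref{lem:generic} and the Kuratowski--Ulam theorem there are comeagre sets $\mathcal G_m\subseteq L^m$ of generic tuples such that $\{v:(\bar u,v)\in\mathcal G_{m+1}\}$ is comeagre for every $\bar u\in\mathcal G_m$.

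Fix a complete metric on $L$. We define elements $f_s\in L$ for $s\in2^{<\omega}$, with $f_\emptyset=1$, and elements $a_s\in L$ for $s\neq\emptyset$, so that $\bar a_s:=(a_{s\res1},\dots,a_s)$ lies in $\mathcal G_{|s|}$. Given $f_s$ and $\bar a_s$, choose $a_{s0}\in W^2$ with $\bar a_{s0}\in\mathcal G_{|s|+1}$. Choose a base $Y$ for $\bar a_{s0}$ so large that $f_sL_Y$ has diameter less than $2^{-|s|}$. Then choose $a_{s1}\in a_{s0}L_Y\setminus W^4$ with $\bar a_{s1}\in\mathcal G_{|s|+1}$. By Lemma~\ref{lem:generic}, some $c\in L_Y$ centralises $\bar a_s$ and satisfies $ca_{s1}c^{-1}=a_{s0}$. Put $f_{s0}=f_s$ and $f_{s1}=f_sc$.

For $\alpha\in2^\omega$ let $f_\alpha=\lim_m f_{\alpha\res m}$. If $\alpha$ extends $s0$ and $\beta$ extends $s1$, then
\[f_\alpha a_{s0}f_\alpha^{-1}=f_sa_{s0}f_s^{-1}=f_\beta a_{s1}f_\beta^{-1}.\]
Since $W$ is large, $f_\alpha^{-1}f_\beta\in W$ for some such $s,\alpha,\beta$. Then $a_{s1}\in W^4$, a contradiction.
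\end{proof}

\section{Subgroups of small index}\label{sec:main}

Throughout this section $\M$ is countable and saturated, $T$ has finite multiplicity, and $T$ has $k$-chain amalgamation over all finite sets of real elements.

\subsection{Flexible arrays}

An \textbf{array} $\w$ consists of elements $x_1,\dots,x_k\in\Gamma$ and finitely many \textbf{rows} $(u_{i,1},\dots,u_{i,k})\in\Gamma^k$. Put $s_{i,1}=1$ and $s_{i,j+1}=u_{i,j}x_js_{i,j}$. The \textbf{value} of row $i$ is
\[w_i:=s_{i,k+1}=u_{i,k}x_k\cdots u_{i,1}x_1.\]
The elements $x_j$ are shared by all rows.

\begin{observation}\label{obs:replace}
\begin{enumerate}[label=(\alph*)]
\item Replacing $x_j$ by $x_jh$ multiplies $w_i$ on the right by $s_{i,j}^{-1}hs_{i,j}$.
\item Replacing $u_{i,j}$ by $u_{i,j}v_j$ for all $j$ multiplies $w_i$ on the right by $\tilde v_k\cdots\tilde v_1$. Here $\tilde v_j=(x_js_{i,j})^{-1}v_j(x_js_{i,j})$, computed in the original array.
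\end{enumerate}
\end{observation}

A \textbf{constraint} is a triple $(A,D,Y)$, where $A\subseteq\Omega$ and $D\subseteq\C$ are finite and $Y$ is a countable model. A change to an array \textbf{respects} the constraint if it leaves unchanged $x_1\res A$, each $x_j\res D$ with $j\geq2$, and each $u_{i,j}\res Y$.

\begin{definition}
An array is \textbf{flexible over $(B,Y)$} if, for each row $i$ and each $h\in\Gamma_B^\circ$, we can give row $i$ the value $w_ih$ by changing its entries $u_{i,j}$ without changing their restrictions to $Y$.
\end{definition}

After such a change the array is still flexible over $(B,Y)$. The next lemma shows that we can make any array flexible while respecting any constraint. The length $k$ does not depend on the number of rows.

\begin{lemma}\label{lem:refresh}
Let $\w$ be an array, $(A,D,Y)$ a constraint and $m\in\C$. There are a finite set $A'$ with $A\subseteq A'\subseteq\Omega$ and a change of $\w$ to an array $\w'$, respecting $(A,D,Y)$, such that:
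\begin{enumerate}[label=(\roman*)]
\item $w'_i\in w_i\Gamma_A^\circ$ for every row $i$;
\item $m\in x'_1(A')$;
\item $\w'$ is flexible over $(A',Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose finite sets $B_k,\dots,B_1\subseteq\C$, in this order, such that for all rows $i$
\[B_j\supseteq D\cup s_{i,j}(A)\quad(j\leq k),\qquad u_{i,j}x_j(B_j)\supseteq B_{j+1}\quad(j<k),\]
and $m\in x_1(B_1)$. Put $B=B_1$. Let $Z$ be a countable model which contains $Y$ and all the sets $x_j(B_j)$, and which every $u_{i,j}$ maps onto itself. We make three rounds of changes, keeping the same notation after each.

\emph{Step 1: making the links independent.} For $j=2,\dots,k$ in turn, use Lemma~\ref{lem:ext} to replace $x_j$ by an element of $x_j\Gamma_{B_j}^\circ$ so that afterwards
\begin{equation}\label{eq:link}
x_j^{-1}(Z)\ind_{B_j}Z\cup\bigcup_is_{i,j}(B).
\end{equation}
This does not alter $x_j\res B_j$. So it does not alter any $s_{i,j'}\res A$, and the inclusions above persist. It also preserves~\eqref{eq:link} for smaller indices. By Observation~\ref{obs:replace}(a), it multiplies each $w_i$ by an element of $\Gamma_A^\circ$.

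\emph{Step 2: adjusting the rows.} Fix a row $i$ and put $X_j=B\cup(x_js_{i,j})^{-1}(Z)$. By induction on $j$ we have $s_{i,j}(B)\supseteq B_j$. So base monotonicity lets us enlarge the base in~\eqref{eq:link} to $s_{i,j}(B)$. For $j\geq2$, invariance of $Z$ gives $s_{i,j}^{-1}(Z)=(x_{j-1}s_{i,j-1})^{-1}(Z)$. Applying $s_{i,j}^{-1}$, we therefore get $X_j\ind_BX_{j-1}$.

By chain amalgamation, and after taking inverses, $\Gamma_{X_k}\cdots\Gamma_{X_1}$ contains a coset $\pi_i\Gamma_B^\circ$. By Observation~\ref{obs:replace}(b), row $i$ can be given any value in $w_i\pi_i\Gamma_B^\circ$ without changing its entries on $Z$. Give it the value $w_i\pi_i$. Each $X_j$ includes a model containing $A$, so $\pi_i\in\Gamma_A^\circ$. Once this is done for all rows, the array is flexible over $(B,Y)$.

\emph{Step 3: moving the base into $\Omega$.} By Lemma~\ref{lem:realise} there is $h\in\Gamma_A^\circ$ with $A':=h^{-1}(B)\subseteq\Omega$. Replace $x_1$ by $x_1h$. This multiplies each $w_i$ by $h$. Since $h\Gamma_{A'}^\circ h^{-1}=\Gamma_B^\circ$, the new array is flexible over $(A',Y)$. Conditions (i) and (ii) hold by construction.
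\end{proof}

\subsection{The proofs of Theorems~\ref{A} and~\ref{B}}

Lemma~\ref{lem:refresh} disturbs the values of the rows. We therefore use two arrays, each of which compensates for the changes made to the other. The conclusion is a form of the Steinhaus property of Rosendal and Solecki~\cite{RS}.

\begin{theorem}\label{thm:main}
For every large $W\subseteq G$ there is a finite $A\subseteq\Omega$ with $G_A^\circ\subseteq W^{16k}$.
\end{theorem}
\begin{proof}
Suppose not. For each finite $A\subseteq\Omega$, choose $\gamma_A\in\Gamma_A^\circ$ extending an element of $G_A^\circ\setminus W^{16k}$. Take $\HH$ as in Section~\ref{sec:L} and containing the family $(\gamma_A)_A$. Enumerate $\Omega=\{a_s:s<\omega\}$ and $\M^*=\{m_s:s<\omega\}$. Let $(Y_s)_{s<\omega}$ be increasing and cofinal in $\Y$.

\emph{The construction.} At the start of stage $s$ we have the following data, all in $\HH$:
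\begin{itemize}
\item two arrays $\w^0,\w^1$ with rows $0,\dots,s$, each with its own constraint $(A^\epsilon,D^\epsilon,Y^\epsilon)$, such that $\w^1$ is flexible over $(A^1,Y^1)$;
\item elements $g_0=1$ and $g_1,\dots,g_s\in\{\gamma_A\}_A$ such that
\begin{equation}\label{eq:main}
w_i^1g_i=w_i^0\qquad(0\leq i\leq s).
\end{equation}
\end{itemize}
Constraints will only increase, and every change to an array will respect its current constraint. By elementarity, each choice below can be made in $\HH$. To begin, let $\w^0=\w^1$ be a flexible array with one row, as provided by Lemma~\ref{lem:refresh}. Stage $s$ has three parts.

(1) Put $g_{s+1}=\gamma_{A^1}$, and add to each array a copy of its row $0$ as row $s+1$. By flexibility, give the new row of $\w^1$ the value $w_0^1g_{s+1}^{-1}$. Then~\eqref{eq:main} holds for $i=s+1$, and $\w^1$ is still flexible.

(2) Enlarge the constraint of $\w^0$ to $(A,D,Y)$ so that, for all $i$ and $j$,
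\[A\supseteq\{a_s\}\cup g_i^{-1}(A^1),\quad D\supseteq\{m_s,(x_j^0)^{-1}(m_s)\},\quad Y\supseteq Y_s\cup(u_{i,j}^0)^{-1}(Y_s).\]
Apply Lemma~\ref{lem:refresh} to $\w^0$ with $m=m_s$, and take $(A',D,Y)$ as its new constraint. This multiplies $w_i^0$ by some $h_i\in\Gamma_A^\circ$. Since $g_ih_ig_i^{-1}\in\Gamma_{A^1}^\circ$, flexibility of $\w^1$ lets us multiply $w_i^1$ by $g_ih_ig_i^{-1}$. This restores~\eqref{eq:main}. Now $\w^0$ is flexible over $(A^0,Y^0)$.

(3) Repeat (2) with the two arrays exchanged and $g_i^{-1}$ in place of $g_i$.

\emph{The limit.} Let $\epsilon\in\{0,1\}$. The constraints have the following effect as $s\to\infty$.
\begin{itemize}
\item $x_1^\epsilon\res\Omega$ converges pointwise to an elementary map $\hat x_1^\epsilon:\M\to\M^*$. It is onto by Lemma~\ref{lem:refresh}(ii).
\item For $j\geq2$, $x_j^\epsilon\res\M^*$ converges pointwise to some $\hat x_j^\epsilon\in\Aut(\M^*)$.
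\item Each $u_{i,j}^\epsilon\res\M^*$ converges in $L$ to some $\hat u_{i,j}^\epsilon$.
\end{itemize}
When row $s+1$ is created, for $s\geq1$, it agrees with row $0$ on $Y_{s-1}$. Neither row changes there afterwards. Hence
\begin{equation}\label{eq:null}
v_{i,j}^\epsilon:=(\hat u_{0,j}^\epsilon)^{-1}\hat u_{i,j}^\epsilon\longrightarrow1\quad\text{in $L$ as }i\to\infty.
\end{equation}

Let $\hat s_{i,j}^\epsilon$ and $\hat w_i^\epsilon$ be the products formed from the limit maps. Composition is continuous for pointwise convergence, and $g_i(\Omega)=\Omega$. So~\eqref{eq:main} gives $\hat w_i^1\circ(g_i\res\Omega)=\hat w_i^0$. In particular $\hat w_0^1=\hat w_0^0$, and therefore
\[g_i\res\Omega=\big((\hat w_0^1)^{-1}\hat w_i^1\big)^{-1}\big((\hat w_0^0)^{-1}\hat w_i^0\big).\]
The map $y_j^\epsilon:=\hat x_j^\epsilon\hat s_{0,j}^\epsilon$ is an isomorphism $\M\to\M^*$ which does not depend on $i$. It defines a homomorphism $\rho_j^\epsilon:L\to G$ by $v\mapsto(y_j^\epsilon)^{-1}vy_j^\epsilon$. As in Observation~\ref{obs:replace}(b),
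\[(\hat w_0^\epsilon)^{-1}\hat w_i^\epsilon=\rho_k^\epsilon(v_{i,k}^\epsilon)\cdots\rho_1^\epsilon(v_{i,1}^\epsilon).\]
Each $(\rho_j^\epsilon)^{-1}(W)$ is large in $L$. By Proposition~\ref{prop:L} and~\eqref{eq:null}, all $2k$ factors $\rho_j^\epsilon(v_{i,j}^\epsilon)$ lie in $W^8$ once $i$ is large. Then $g_i\res\Omega\in W^{16k}$, a contradiction.
\end{proof}

Theorem~\ref{A} follows, by Section~\ref{sec:chains} and the examples of large sets in Section~\ref{sec:prelim}.

\begin{proof}[Proof of Theorem~\ref{B}]
By Fact~\ref{fact:lascar}, $G_A^\circ$ is an $F_\sigma$ subgroup of $G_A$. By $G$-finiteness it has finite index, so it is non-meagre and hence open. Theorem~\ref{A} now gives the small index property and automatic continuity. Uniqueness of the Polish topology follows from the open mapping theorem.
\end{proof}

\section{Uniqueness of the Polish topology}\label{sec:unique}

In this section $\M$ is $\omega$-categorical and satisfies \hyp{} over imaginaries. We fix $k$ such that $T$ has $k$-chain amalgamation over all finite sets of imaginaries.

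\subsection{Descending from the monster model}

\begin{lemma}\label{lem:descent}
Let $A_1,\dots,A_k\subseteq\Omega$ be finite. If $g\in G$ has an extension in $\Gamma_{A_1}^\circ\cdots\Gamma_{A_k}^\circ$, then $g\in G_{A_1}^\circ\cdots G_{A_k}^\circ$.
\end{lemma}
\begin{proof}
Put $B=\bigcup_jA_j$. We claim that if $t\in\Gamma$ and $t(B)\subseteq\Omega$, then $t\Gamma_B^\circ$ contains an element mapping $\Omega$ onto itself. Suppose that $t'\in t\Gamma_B^\circ$, and that $B'\supseteq B$ is finite with $B'\cup t'(B')\subseteq\Omega$. By Lemma~\ref{lem:realise}, we can change $t'$ within $t'\Gamma_{B'}^\circ$ so that the image, or the preimage, of a given point of $\Omega$ lies in $\Omega$. Going back and forth produces an element of $G$ which agrees on each finite subset of $\Omega$ with an element of $t\Gamma_B^\circ$. Diameters are bounded, so by Fact~\ref{fact:lascar}(a),(b) its extensions lie in $t\Gamma_B^\circ$. This proves the claim.

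Let $h_1\cdots h_k$ extend $g$, where $h_j\in\Gamma_{A_j}^\circ$, and put $t_j=h_1\cdots h_j$ for $0\leq j\leq k$. By Lemma~\ref{lem:realise}, some $\sigma\in\Gamma_{B\cup g(B)}^\circ$ moves all the sets $t_j(B)$ into $\Omega$. By the claim, choose $t'_j\in\sigma t_j\Gamma_B^\circ$ mapping $\Omega$ onto itself. We may take $t'_0=1$ and $t'_k=t_k$. Then $(t'_{j-1})^{-1}t'_j\in\Gamma_B^\circ h_j\Gamma_B^\circ\subseteq\Gamma_{A_j}^\circ$. The restrictions of these $k$ elements to $\Omega$ have product $g$.
\end{proof}

\subsection{Normal subgroups}

\begin{lemma}\label{lem:normal}
Let $K$ be a closed normal subgroup of $G$ which does not have finite exponent. Then some non-trivial element of $K$ fixes every element of $\M^{\eq}$ whose $K$-orbit is finite.
\end{lemma}
\begin{proof}
List as $O_1,O_2,\dots$ the $G$-orbits in $\M^{\eq}$ on which $K$ has finite orbits. Let $K_i$ be the pointwise stabiliser in $K$ of $O_1\cup\dots\cup O_i$. It is closed and normal in $G$. All $K$-orbits inside one $O_j$ have the same size, so $K/K_i$ has finite exponent. Hence $K_i\neq1$.

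For each $r$, the orbit equivalence relations of the $K_i$ on $\Omega^r$ are $G$-invariant and decreasing. As $G$ is oligomorphic, they are eventually equal to a single relation $\sim_r$. If $\bar a\sim_r\bar b$, then for each $c$ there is $d$ with $\bar ac\sim_{r+1}\bar bd$: use $K_i$ for large $i$. Since no $K_i$ is trivial, there are $a\neq b$ with $a\sim_1b$. A back-and-forth gives a permutation sending $a$ to $b$ which agrees on every finite set with an element of every $K_i$. It lies in $\bigcap_iK_i$.
\end{proof}

The last step of the next proof is a special case of an argument of Ab\'ert~\cite{Abert}.

\begin{lemma}\label{lem:noalg}
If $\M$ has no algebraicity, then no non-trivial normal subgroup $K$ of $G$ has finite exponent.
\end{lemma}
\begin{proof}
Let $a$ be a point moved by $K$, and let $F\subseteq\Omega\setminus\{a\}$ be finite. We claim that $K_F$ moves $a$. Take $f\in K$ with $f(a)\neq a$. After conjugating by an element of $G_a$, we may assume that $f(a)\notin F$. Choose $g\in G$ fixing $F\cup f(F)\cup\{a\}$ pointwise and moving $f(a)$. Then $f^{-1}g^{-1}fg\in K$ fixes $F$ pointwise and moves $a$.

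Now suppose that $a$ lies in a cycle of some $f\in K$ of finite length $r$. Choose $c\in K$ moving $a$ and fixing the other points of this cycle. The orbit of $a$ under $cf$ then has more than $r$ points. So the orders of the elements of $K$ are unbounded.
\end{proof}

\subsection{The proof of Theorem~\ref{C}}

\begin{proof}
Let $\tau$ be a Polish group topology on $G$. Let $\Delta$ be the closure of the diagonal in $(G,\pw)\times(G,\tau)$, and put $K=\{g:(g,1)\in\Delta\}$. This is a $\pw$-closed normal subgroup. If $K=1$ then the diagonal is closed, and $\tau=\pw$ by the closed graph theorem. Suppose that $K\neq1$. By assumption $K$ does not have finite exponent, so Lemma~\ref{lem:normal} provides an element $g\neq1$.

Let $W$ be any symmetric $\tau$-neighbourhood of $1$. By Theorem~\ref{A} there is a finite tuple $A$ with $G_A^\circ\subseteq W$. Since $K$ lies in the $\pw$-closure of $W$, every tuple $A'\in K\cdot A$ is the image of $A$ under an element of $W$. Hence $G_{A'}^\circ\subseteq W^3$ for every such $A'$.

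The orbit equivalence relation of $K$ on tuples of this length is $G$-invariant, and so definable. Let $e\in\M^{\eq}$ be the class of $A$. As $K$ fixes $e$, every element of $\acl^{\eq}(e)$ has a finite $K$-orbit, and so is fixed by $g$. By Fact~\ref{fact:lascar}(c), the extensions of $g$ lie in $\Gamma_e^\circ$.

By Observation~\ref{obs:models}, $\Gamma_e^\circ=\Gamma_{X_1}\cdots\Gamma_{X_k}$ for some conjugates $X_j$ of $\M$ over $e$. Let $A_j\subseteq X_j$ correspond to $A$. Applying an element of $\Gamma_e$, we may assume that all $A_j$ lie in $\Omega$. Then $A_j\in K\cdot A$, and Lemma~\ref{lem:descent} gives
\[g\in G_{A_1}^\circ\cdots G_{A_k}^\circ\subseteq W^{3k}.\]
Neither $g$ nor $k$ depends on $W$. Since $\tau$ is Hausdorff, $g=1$, a contradiction.

If $\M$ has no algebraicity, Lemma~\ref{lem:noalg} shows that the above applies. Every isomorphism $\Aut(\M)\to\Aut(\N)$ is then a homeomorphism. Between the automorphism groups of $\omega$-categorical structures with no algebraicity, every topological isomorphism is induced by a bijection of the domains (\cite{Rubin}; see also~\cite{FP}).
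\end{proof}

\section{Model-theoretic applications and examples}\label{sec:examples}

\subsection{Amenable automorphism groups}

That amenability controls Lascar strong types is known from~\cite{KP,HKP}. We include a short proof of the uniform statement which we need.

\begin{prop}\label{prop:measure}
Let $T$ be $\omega$-categorical and let $B$ be a finite set, possibly of imaginaries. Suppose that every type of a finite tuple over $B$ extends to a global $\Gamma_B$-invariant Keisler measure. Then $B$ is an extension base, and Lascar strong types over $B$ have diameter at most $4$. The supposition holds for every $B$ if $\Aut(\M)$ is amenable.
\end{prop}
\begin{proof}
Let $\mu$ be such a measure extending $p=\tp(a/B)$. Formulas which divide over $B$ have measure zero, so $p$ does not fork over $B$.

Let $\beta(x,y)$ define $d_B(x,y)\leq1$. There are boundedly many types over a model. So, by compactness, finitely many conjugates of $\beta(x,a)$ cover $p$, and $\mu(\beta(x,a))>0$. The relation $S(y,z)$ given by $\mu(\beta(x,y)\wedge\beta(x,z))>0$ is invariant, and so definable over $B$. It is stable by~\cite[Section~2]{Hrushovski}, and it implies $d_B(y,z)\leq2$.

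By local stability~\cite[Chapter~1]{Pillay}, there is a global $S$-type $q(z)$ which is definable over $\acl^{\eq}(B)$ and consistent with $\stp(a/B)$. Choose realisations $b_0,b_1,\dots$ of $\stp(a/B)$, each realising $q$ over the preceding ones. The sets $\beta(x,b_i)$ have equal positive measure, so $S(b_i,b_j)$ holds for some $i<j$. Thus $S(b_i,z)\in q$. By definability, $S(a',z)\in q$ for every realisation $a'$ of $\stp(a/B)$. Realising $q$ over $aa'$ gives $d_B(a,a')\leq4$.

For the last statement, we may assume that $B\subseteq\M^{\eq}$. Open subgroups of amenable groups are amenable. So $G_B$ preserves a probability measure on the space of types over $\M$ extending $p$. The measure of $\varphi(x,c)$ depends only on $\varphi$ and $\tp(c/B)$, and this rule defines a global invariant measure.
\end{proof}

Hence Theorems~\ref{A}--\ref{C} apply to all $\omega$-categorical $\NSOP_n$ structures with amenable automorphism group. Proposition~\ref{prop:measure} also applies over finite real sets when types over finite algebraically closed sets have global invariant extensions: average over the finitely many conjugates of such an extension.

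\subsection{On the scope of the theorems}

Suppose that $\M$ is $\omega$-categorical, satisfies \hyp, and has weak elimination of imaginaries. Then $\Gamma_A^\circ=\Gamma_{\acl(A)}$ for finite $A$, so $\M$ is $G$-finite. By Theorem~\ref{B} and~\cite{AZ}, the abstract group $\Aut(\M)$ determines $\M$ up to bi-interpretability among $\omega$-categorical structures. By the transfer theorem of~\cite{MP}, every isomorphism from $\EEmb(\M)$ onto a closed transformation monoid on a countable set is a homeomorphism. This applies to the simple one-based $\omega$-categorical structures with weak elimination of imaginaries studied in~\cite{NGMP}, and one-basedness is not needed. Nor do we need any extension property for partial automorphisms.

The Cherlin--Hrushovski structure is simple and fails the small index property. So $G_A^\circ$ cannot be replaced by $G_A$ in Theorem~\ref{A}. The counterexample to reconstruction in~\cite{EH,BEKP} is built from a non-trivial finite central subgroup, which the assumption of Theorem~\ref{C} excludes.

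Theorem~\ref{D} fails for $(\mathbb Q;<)$. Points $c_1<\dots<c_k$ form an independent chain, and every element of the product of their stabilisers sends $c_k$ above $c_1$. Other choices of chain work in that structure. We do not know how to make such choices for all rows of an array at once in an arbitrary theory. This is the main obstacle to proving Lascar's conjecture in full by our method.

\end{document}
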